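# The Freiheitssatz for one-relator products with a squared relator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Howie conjectured that the factors $A$ and $B$ embed in $(A*B)/\langle\langle w^m\rangle\rangle$ whenever $m\ge2$ and $w$ is cyclically reduced of length at least two. We prove this for arbitrary $A$ and $B$, provided that no letter of $w$ has order $2$ or $3$. The new case is $m=2$. In particular, the conjecture holds for all torsion-free groups, and for these we also prove that the quotient is hyperbolic relative to $\{A,B\}$. The proof counts the collisions of a multiple car motion whose schedule is chosen at random.

## 1. Introduction

Throughout, $w=a_1b_1\cdots a_nb_n$, where $n\ge1$, $a_i\in A\setminus\{1\}$ and $b_i\in B\setminus\{1\}$. The $a_i$ and $b_i$ are the *letters* of $w$. We put
$$G=(A*B)/\langle\langle w^m\rangle\rangle .$$

**Conjecture** (Howie [H87, Problem 6.2]; see also [Che]). *If $m\ge2$, then $A$ and $B$ embed in $G$.*

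### Previous results

Howie proved the conjecture for $m\ge4$ [H89]. Duncan and Howie proved it for $m=3$ when no letter has order $2$ [DH92]. Chinyere [Chi] allowed certain letters of order $2$, and described the case $m=2$ as largely open.

For $m=2$, the known results restrict either the factors or the word.

- The conjecture holds for subgroups of $PSL_2(\mathbb C)$ [FHR].
- It holds for left-orderable factors, even with $m=1$, by Chen and Lodha [CL]. This extends the theorem of Brodskiĭ, Howie and Short on locally indicable factors.
- It holds for various special words (see [DH93]), and for words of length at most $8$ over torsion-free factors [EH].
- If $B=\langle t\rangle$ is infinite cyclic and $t$ has nonzero exponent sum, then $A$ embeds by the recent preprint [OAI] on nonsingular equations.

For $m=2$, Le Thi Giang [Le] proved relative hyperbolicity when $A$ is torsion-free, $B=\langle t\rangle$, and the exponent sum is $1$. Klyachko and Lurye [KL] weakened "torsion-free" to "without involutions". González, Mittal and Wood [GMW] proved it for all words over left-orderable factors. To my knowledge, both the embedding and relative hyperbolicity were open for general torsion-free factors.

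### New results

For $u\in\langle\langle w^m\rangle\rangle$, let $\operatorname{Area}(u)$ be the least number of conjugates of $w^{\pm m}$ with product $u$. Let $|u|$ be the free product length of $u$. By Osin's definition [O], a linear bound on the area means that $G$ is hyperbolic relative to $\{A,B\}$.

**Theorem 1.** *Let $A$ and $B$ be arbitrary groups, let $m\ge2$, and suppose that no letter of $w$ has order $2$ or $3$.*

*(a) $A$ and $B$ embed in $G$. Elements of $A\cup B$ that are conjugate in $G$ are conjugate in $A*B$.*

*(b) $w$ has order exactly $m$ in $G$.*

*(c) If $m\ge3$, then $\operatorname{Area}(u)\le |u|/(m-2)$ for all $u\in\langle\langle w^m\rangle\rangle$.*

Thus Howie's conjecture holds for all groups without elements of order $2$ or $3$.

**Theorem 2.** *If $A$ and $B$ are torsion-free, then $G$ is hyperbolic relative to $\{A,B\}$ for every $w$ and every $m\ge2$.*

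Levin's conjecture asserts that every equation over a torsion-free group has a solution in an overgroup. We obtain it for all equations that are proper powers, including those with exponent sum zero.

**Corollary 3.** *Let $H$ be a group and let $v(t)=c_1t^{\epsilon_1}\cdots c_nt^{\epsilon_n}$, with $n\ge1$, $c_i\in H$ and $\epsilon_i=\pm1$. Suppose that $c_i$ has order greater than $3$ (possibly infinite) whenever $\epsilon_{i-1}=-\epsilon_i$, with indices modulo $n$. Then $v(t)^m=1$ has a solution in an overgroup of $H$ for every $m\ge2$.*

*In particular, this holds if $H$ is torsion-free and $v\in H*\langle t\rangle$ is not conjugate into $H$.*

We do not settle Howie's conjecture for words with letters of order $2$ or $3$, nor Levin's conjecture for $m=1$.

### Method and credit

Our count resembles the one in [Le]. There one puts $m$ cars on each $w^m$-cell of a diagram, so that Klyachko's multiple motion lemma [K93, K05] forces $m-1$ collisions per cell. An upper bound on collisions then bounds the area. In [Le], the exponent sum condition supplies a schedule with no interior collisions.

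Here we allow interior collisions and bound their expected number. The schedule comes from an ordering of the sides of the relator, as in the stackings of Louder and Wilton [LW] and Chen and Lodha [CL]. There are two new ingredients. Section 4 constructs such an ordering from any ranking of the letters, with no group order or action. Section 5 constructs a random ranking that treats each relation $xy=z$ as a group order would, with probability at least $1/2$. This is exactly the probability needed for squares.

## 2. Diagrams

Replacing $w$ by its root and increasing $m$, we may assume that $w$ is not a proper power. Write $w=g_0g_1\cdots g_{N-1}$, with indices in $\mathbb Z/N$. Then $N$ is even, and the sequence $(g_i)$ has no smaller period.

A *diagram* is a closed connected oriented surface $\Sigma$ made from finitely many polygons, called *faces*, by gluing their *sides* in pairs. Each glued pair is an *edge*. The corners of each face are labelled alternately by elements of $A\setminus\{1\}$ and $B\setminus\{1\}$. All corners at a vertex have labels in the same factor.

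Face labels are read anticlockwise. The label of a vertex is the product of its corner labels read clockwise, and is defined up to conjugacy. A vertex is *regular* if its label is $1$, and *singular* otherwise. Its *degree* is its number of corners, so a regular vertex has degree at least $2$. If there are $V$ vertices, $E$ edges and $F$ faces, then
$$\sum_v(\deg v-2)=2E-2V=2\bigl(F-\chi(\Sigma)\bigr). \tag{1}$$

A *$w$-face of exponent $d\neq0$* is a face labelled $w^d$. Its corners have *positions* in $\mathbb Z/N$.

- If $d>0$, positions increase anticlockwise, and a corner in position $i$ has label $g_i$.
- If $d<0$, positions increase clockwise, and a corner in position $i$ has label $g_i^{-1}$.

Direct the sides in the sense of increasing position. A side running from a corner in position $i-1$ to one in position $i$ has position $i$. So a corner in position $i$ has an *incoming* side in position $i$ and an *outgoing* side in position $i+1$.

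All faces will be $w$-faces, except possibly one *exterior* face. A diagram is *reduced* if no two sides of $w$-faces in the same position are glued together.

We recall the standard way to obtain diagrams (compare [H89]). A *relation* is a list of nontrivial elements of $A*B$ having conjugates whose product is $1$. In our lists, each entry is a designated power of $w$ or an element of $A\cup B$, apart from at most one further cyclically reduced word, which will label the exterior face.

Join classifying spaces of $A$ and $B$ by an interval with midpoint $*$. A relation gives a map to this space from a sphere with one hole for each entry. Arrange that the boundaries of holes labelled in $A\cup B$ miss $*$, and that the other boundaries cross $*$ once between consecutive letters. Make the map transverse to $*$, so that the preimage of $*$ consists of arcs and circles.

The arcs and the holes they meet form a graph on the sphere. The complementary regions of any connected component $P$ of this graph are discs. So the dual of $P$ is a spherical diagram $\Delta(P)$, with one face for each hole in $P$. It has two properties.

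**(D1)** *Up to inversion, the label of a vertex is a product of conjugates of the labels of the holes lying in the corresponding region.*

Indeed, the arcs map to $*$, so the boundary of the region represents the vertex label.

**(D2)** *If $\Delta(P)$ is not reduced, then two entries $w^d,w^{d'}$ with $dd'<0$ can be replaced by the single entry $w^{d+d'}$, or deleted if $d+d'=0$, to give another relation.*

To see this, suppose that two sides in position $i$ are glued. Since $g_{i-1}$ and $g_i$ lie in different factors, the gluing matches corners in equal positions. By orientability, the two faces have exponents $d,d'$ of opposite signs, and so they are distinct. The boundary of a neighbourhood of the two holes and the connecting arc represents $(g_ig_{i+1}\cdots g_{i-1})^{d+d'}$. Delete this neighbourhood, and fill in the new hole if $d+d'=0$.

## 3. Counting collisions

A *schedule* declares each side *high* or *low*, so that every edge has one side of each kind. For a face $\Phi$, let $d_\Phi$ be the number of corners at which, going anticlockwise, a high side is followed by a low side. A vertex is a *collision* if every corner at it has one high side and one low side.

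To picture this, put $d_\Phi$ cars on the boundary of $\Phi$. Each car drives through one high stretch by day and one low stretch by night. Cars never meet inside an edge, and at a collision vertex they all arrive together at dusk or at dawn. The next lemma is the multiple motion lemma of [K05] for such motions.

**Lemma 4.** *The number $C$ of collisions satisfies*
$$C\ge\chi(\Sigma)+\sum_\Phi(d_\Phi-1).$$

*Proof.* Exactly half of the ends of sides at a vertex are high. So a vertex that is not a collision has a corner with two high sides. There are $E$ high sides in all, and each is followed in its face by a low side or by a high side. Hence $E\ge\sum d_\Phi+(V-C)$. Now use $V-E+F=\chi(\Sigma)$. ∎

## 4. A schedule from an arbitrary ranking

Let $S=\{g_i^{\pm1}\}$, and assume that no letter has order $2$. A *ranking* of $S$ is an injective function $\rho:S\cup\{1\}\to\mathbb R$ such that $\rho(1)=0$ and, for each $x\in S$, the numbers $\rho(x)$ and $\rho(x^{-1})$ have opposite signs. Write $e(x)=\operatorname{sgn}\rho(x)$. No compatibility with multiplication is required.

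Fix a ranking. The following lemma is a discrete relative of the fixed point argument in [CL].

**Lemma 5.** *There are a function $\varepsilon:\mathbb Z\to\{\pm1\}$ and integers $h_i$, for $i\in\mathbb Z/N$, such that*
$$h_i\equiv i \pmod 2,\qquad h_{i+1}=h_i+\varepsilon(h_i)\,e(g_i).$$

*Proof.* Choose $\sigma=\pm1$ with $\sigma\sum_i e(g_i)\ge0$. Put $\varepsilon(h)=\sigma$ for $h<0$ and $\varepsilon(h)=-\sigma$ for $h\ge0$.

The map $T_i(h)=h+\varepsilon(h)e(g_i)$ moves each integer by $\pm1$, so it is nondecreasing on each parity class. Therefore $T=T_{N-1}\circ\cdots\circ T_0$ is a nondecreasing map from $2\mathbb Z$ to itself. Moreover,
$$T(-N)=-N+\sigma\sum_i e(g_i)\ge-N,\qquad T(N)=N-\sigma\sum_i e(g_i)\le N.$$
The iterates of $-N$ under $T$ are thus nondecreasing and bounded, so they reach a fixed point $h_0$. Put $h_{i+1}=T_i(h_i)$. ∎

Call $h_i$ the *height* of a corner in position $i$. Put $\rho_i=\varepsilon(h_i)\rho(g_i)$, so that $h_{i+1}-h_i=\operatorname{sgn}\rho_i$. Define the *key* of a side in position $i+1$ to be the infinite sequence
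$$\kappa_{i+1}=(h_i+h_{i+1},\ \rho_i,\ h_{i-1}+h_i,\ \rho_{i-1},\ \dots)=(h_i+h_{i+1},\ \rho_i,\ \kappa_i). \tag{2}$$
Keys are ordered lexicographically. The pair $(h_i+h_{i+1},\rho_i)$ determines $h_i$, and hence $g_i$. Since $(g_i)$ has no smaller period, the $N$ keys are distinct.

Define a schedule on a reduced diagram as follows.

- On an edge with both sides in $w$-faces, the side with the larger key is high.
- On an edge between a $w$-face and the exterior face, the side of the $w$-face is high exactly when its key is the largest of all $N$ keys.
- On any other edge, choose arbitrarily.

Sides with the largest key are always high, and sides with the smallest key are always low. Hence
$$d_\Phi\ge|d|\quad\text{for every $w$-face $\Phi$ of exponent $d$.} \tag{3}$$

We now determine where collisions can occur. At a corner in position $i$, give the outgoing side the *tag* $g_i$ and the incoming side the tag $1$.

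Let $v$ be a regular vertex not on the exterior face, with corners $c_1,\dots,c_r$ in clockwise order. Each corner has a first and a second side in the anticlockwise order of its face. The second side of $c_l$ is glued to the first side of $c_{l+1}$. Let $q_l$ and $p_l$ be the tags of the first and second sides of $c_l$. Whatever the sign of the face, the label of $c_l$ is $q_l^{-1}p_l$.

Accordingly, define a *pattern of length $r$* to be a cyclic sequence of pairs $(q_l,p_l)$, each of the form $(1,g)$ or $(g,1)$ with $g\in S$, such that
$$q_1^{-1}p_1\cdots q_r^{-1}p_r=1 .$$
The pattern of $v$ does not depend on $\rho$. Call $\rho$ *bad* for a pattern if the numbers
$$\delta_l=\rho(p_l)-\rho(q_{l+1})\qquad(l\in\mathbb Z/r)$$
are all nonnegative or all nonpositive, and are not all zero.

**Lemma 6.** *If a regular vertex $v$ not on the exterior face is a collision, then $\rho$ is bad for its pattern.*

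*Proof.* At a collision, the second sides of the corners are all high or all low. Suppose they are all high; the other case is symmetric. Then, for every $l$,
$$\text{key of the second side of }c_l\ >\ \text{key of the first side of }c_{l+1}. \tag{4}$$

The corners at $v$ are labelled in one factor, so their heights have the same parity. Both sides of a corner of height $h$ have keys beginning with $2h\pm1$. If $c_{l+1}$ were higher than $c_l$, it would be higher by at least $2$, and (4) would fail. Going around $v$, we conclude that all its corners have the same height $h$.

For a corner in position $i$ and of height $h$, the keys begin as follows.

| Side | First two entries of the key |
|---|---|
| outgoing, $\rho_i<0$ | $(2h-1,\ \rho_i)$ |
| incoming | $(2h-1,\ \text{positive})$ or $(2h+1,\ \text{negative})$ |
| outgoing, $\rho_i>0$ | $(2h+1,\ \rho_i)$ |

So two sides at $v$ with different tags $p$ and $q$ compare in the same way as $\varepsilon(h)\rho(p)$ and $\varepsilon(h)\rho(q)$. By (4), $\varepsilon(h)\delta_l\ge0$ for every $l$.

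Suppose that all $\delta_l$ vanish. Then the two sides in (4) are either both incoming, or both outgoing with the same tag. In the latter case their keys have the same first two entries, so by (2) they compare as the incoming sides of the same corners do. In both cases, the incoming side of $c_l$ has a larger key than the incoming side of $c_{l+1}$. This cannot hold for all $l\in\mathbb Z/r$. ∎

A *triple* is $(x,y,z)\in S^3$ with $xy=z$. A ranking *respects* the triple if $\rho(z)-\rho(y)$ has the same sign as $\rho(x)$.

**Lemma 7.** *No ranking is bad for a pattern of length $2$. For each pattern of length $3$, there is a triple that no bad ranking respects.*

*Proof.* Reversing the cyclic order and interchanging each $p_l$ with $q_l$ gives another pattern and negates the numbers $\delta_l$. So we may assume that at least half of the pairs have the form $(1,g)$. Up to rotation there are four cases, with $z=xy$ in the last two.

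| Pattern | The numbers $\delta_l$ |
|---|---|
| $(1,x),(1,x^{-1})$ | $\rho(x),\ \rho(x^{-1})$ |
| $(1,x),(x,1)$ | $0,\ 0$ |
| $(1,x),(1,y),(1,z^{-1})$ | $\rho(x),\ \rho(y),\ \rho(z^{-1})$ |
| $(1,x),(1,y),(z,1)$ | $\rho(x),\ \rho(y)-\rho(z),\ 0$ |

In the first two cases $\rho$ is never bad. In the last two, if $\rho$ is bad, then $\rho(z)-\rho(y)$ and $\rho(x)$ have opposite signs. ∎

## 5. Random rankings

All probability distributions below have finite support.

**Proposition 8.** *Let $S=S^{-1}$ be a finite subset of a group, containing no element of order $1$, $2$ or $3$. There is a random ranking of $S$ that respects each triple with probability at least $1/2$.*

*Proof.* Enlarge $S$ so that with each $x$ it contains every generator of $\langle x\rangle$. The set remains finite. It splits into *classes*, each consisting of the generators of one cyclic subgroup.

We take $\rho(x)=e(x)\omega(x)$, where $e(x^{-1})=-e(x)$. The *weights* $\omega(x)$ are positive, and $\omega(x)=\omega(x')$ exactly when $x'=x^{\pm1}$.

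Given a triple $(x,y,z)$, put $u=z$ and $v=y^{-1}$. Then $x=uv$, and $\rho(z)-\rho(y)=\rho(u)+\rho(v)$. This sum has sign $e(t)$, where $t$ is the heavier of $u$ and $v$. If their weights are equal, then $u=v=t$, because $uv\ne1$. So it suffices to arrange that
$$\mathbb E\,[\,e(uv)\,e(t)\,]\ge0\qquad\text{whenever }u,v,uv\in S. \tag{5}$$

**Step 1: reduction to one cyclic group.** Fix a linear order of the classes in which the class of $x'$ comes after that of $x$ whenever $\langle x'\rangle\subsetneq\langle x\rangle$. Make all elements of a later class heavier than all elements of an earlier one. The signs and the order of weights within a class will be chosen independently for different classes, with each $e(x)$ of mean zero.

Suppose that $u$ and $v$ lie in different classes, so that $t$ is not random. If $uv$ were in the class of $t$, the other factor would lie in $\langle t\rangle$. It would generate a proper subgroup and so be heavier than $t$, which is impossible. Hence $e(uv)$ and $e(t)$ are independent, and the expectation in (5) is zero.

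The expectation is also zero if $u$ and $v$ lie in one class and $uv$ lies in another.

It remains to treat the case where $u$, $v$ and $uv$ all generate the same cyclic group $Z$. This cannot happen if $Z$ is infinite or has even order. For such classes, take any weights and independent fair signs, one for each inverse pair.

Now let $Z$ have odd order $n\ge5$. Identify $Z$ with the additive group $\mathbb Z/n$ by a uniformly random isomorphism. The class becomes the set $U$ of units. We will specify fixed weights and random signs on $U$. For $u,v,u+v\in U$, let
$$\beta(u,v)=\mathbb E\,[\,e(u+v)\,e(t)\,],$$
where the expectation is over those signs. Note that $\beta(u,v)=\beta(v,u)=\beta(-u,-v)$. Because the isomorphism is random, (5) will follow from
$$\sum_{a\in U}\beta(au,av)\ge0. \tag{6}$$

**Step 2: $n=5$.** Make $\pm2$ heavier than $\pm1$, and let $e(1)=e(2)$ be a fair sign. Up to scaling and interchange, $(u,v)$ is $(1,1)$ or $(1,2)$. We have
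$$\beta(1,1)=1,\quad\beta(2,2)=-1,\qquad\beta(1,2)=-1,\quad\beta(2,4)=1 .$$
So (6) holds.

**Step 3: $n\ge7$.** The order $L$ of $2$ in the multiplicative group $U/\{\pm1\}$ is at least $3$. Choose representatives $y_1,\dots,y_M\in U$ of the cosets of $\langle2\rangle$ in this group so that
$$3y_i\notin\{\pm y_j,\ \pm2y_j\}\qquad\text{for all }j\le i. \tag{7}$$

This is possible. If $3\mid n$, the condition is automatic, since $3y_i$ is not a unit. Otherwise choose the $y_i$ in turn. The case $j=i$ holds because $3\not\equiv\pm1,\pm2\pmod n$. Multiplication by $3$ maps the $i$th coset bijectively onto a single coset. So the conditions with $j<i$ exclude at most two of the $L\ge3$ choices for $\pm y_i$.

Order the weights increasingly as
$$y_1,\ 2y_1,\ y_2,\ 2y_2,\ \dots,\ y_M,\ 2y_M,$$
followed by the elements $2^ly_i$ with $2\le l<L$, in order of increasing $l$. This list contains one element from each pair $\pm x$ in $U$. Give its members independent fair signs, except that $e(2y_i)=e(y_i)$. By (7), each $3y_i$ is either a non-unit or heavier than both $y_i$ and $2y_i$.

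Let $u,v,u+v\in U$, with $u$ at least as heavy as $v$. Then $\beta(u,v)=0$ unless $e(u+v)$ and $e(u)$ are dependent. This can happen in two ways.

- *$u+v=\pm u$.* Then $v=-2u$ and $\beta=-1$. Since $u$ is heavier than $2u$, we have $u=\pm2^{L-1}y_i$ for some $i$.
- *Up to sign, $u$ and $u+v$ are $y_i$ and $2y_i$ in some order.* The possibility $v=\pm3y_i$ is excluded, because $v$ is a unit no heavier than $u$. This leaves $(u,v)=\pm(y_i,y_i)$ and $(u,v)=\pm(2y_i,-y_i)$. In these cases $\beta=+1$.

Thus, up to interchange, $\beta$ is negative only on pairs of the form $(a,-2a)$. On these pairs it equals $-1$ for $a=\pm2^{L-1}y_i$, equals $+1$ for $a=\pm y_i$, and vanishes otherwise. These values sum to zero, and (6) follows. ∎

For Theorem 2 we need a strict improvement.

**Proposition 9.** *Let $S=S^{-1}$ be a finite set of nontrivial elements of a torsion-free group. There is a random ranking that respects each triple with probability greater than $1/2$, and is bad for each pattern of length $4$ with probability less than $1$.*

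*Proof.* The classes in Proposition 8 are now the pairs $\{x,x^{-1}\}$. Call a triple $(x,y,z)$ *cyclic* if one of $y,z$ is a power of the other.

**Step 1: non-cyclic triples.** Fix a non-cyclic triple $(x,y,z)$. The subgroups $\langle y\rangle$ and $\langle z\rangle$ are incomparable, so in Proposition 8 we may make their classes consecutive. To do so, first list the classes whose subgroups properly contain $\langle y\rangle$ or $\langle z\rangle$, then the classes of $y$ and $z$, and then the rest.

The elements $x,y,z$ lie in three different classes, so their signs are independent. With probability $1/4$, therefore, $e(y)=e(z)$ and the triple is not respected. In that event, exchange the values $\rho(y)$ and $\rho(z)$.

These values are adjacent and have the same sign, so no sign and no other comparison changes. Only the triples $(x,y,z)$ and $(x^{-1},z,y)$ are affected, and both become respected. The new random ranking respects $(x,y,z)$ with probability at least $3/4$, and every triple with probability at least $1/2$.

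Average these distributions over all non-cyclic triples; if there are none, keep the original distribution. The result, $\mu$, respects every triple with probability at least $1/2$, and every non-cyclic triple with probability greater than $1/2$.

**Step 2: cyclic triples.** Call two nontrivial elements *commensurable* if the cyclic groups they generate intersect nontrivially. Choose a representative $c$ of each commensurability class. Put $\lambda(x)=k/l$ when $x^l=c^k$ with $k,l\ne0$. This is well defined because $c$ has infinite order, and $\lambda(x^j)=j\lambda(x)$ for $j\neq0$.

Every cyclic triple therefore satisfies $\lambda(z)-\lambda(y)=\lambda(x)\ne0$. So a small injective perturbation of $\lambda|_S$ gives a ranking that respects all cyclic triples. Mix it into $\mu$ with sufficiently small positive probability. Every triple is now respected with probability greater than $1/2$.

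**Step 3: patterns of length four.** We claim that every pattern has a ranking that is not bad for it. Suppose instead that every ranking is bad for some pattern. Consider those pairs $(p_l,q_{l+1})$ whose entries are distinct. There is at least one such pair, and the product of the corresponding elements $p_lq_{l+1}^{-1}$, taken in order, is $1$.

Rankings are dense in the vector space of functions $\rho$ on $S\cup\{1\}$ satisfying $\rho(x^{-1})=-\rho(x)$. Each of our pairs $(p,q)$ defines a nonzero linear form $\rho(p)-\rho(q)$ on this space. These forms never take opposite signs, so they are positive multiples of one another. There are two possibilities.

- The forms are positive multiples of $\rho(x)$ for some $x\in S$. Then each pair is $(x,1)$, $(1,x^{-1})$ or $(x,x^{-1})$. So the product is a positive power of $x$.
- Each pair is $(p,q)$ or $(q^{-1},p^{-1})$, for fixed $p,q\in S$ with $p\ne q^{\pm1}$. Both cannot occur, because there is a ranking with $\rho(p)>\rho(q)>0>\rho(p^{-1})>\rho(q^{-1})$, and it would not be bad. So the product is again a positive power of one nontrivial element.

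Both possibilities contradict torsion-freeness, which proves the claim.

There are finitely many patterns of length $4$. For each of them, mix in a ranking that is not bad for it. Use probabilities small enough to preserve the strict inequalities for triples. ∎

**Corollary 10.** *If no letter of $w$ has order $2$ or $3$, there is a random ranking that is bad for each pattern of length $r$ with probability at most $\theta(r-2)$, where $\theta=1/2$. If $A$ and $B$ are torsion-free, one can take some $\theta=\theta(w)<1/2$.*

*Proof.* There are no patterns of length $1$. Lengths $2$ and $3$ are covered by Lemma 7 and Proposition 8. For $r\ge4$ we have $(r-2)/2\ge1$.

In the torsion-free case, use Proposition 9. There are finitely many patterns of lengths $3$ and $4$, so some $\theta\in[1/3,1/2)$ works for all of them. For $r\ge5$ we then have $\theta(r-2)\ge1$. ∎

## 6. Proofs of the main results

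**Theorem 11.** *Suppose that no letter of $w$ has order $2$ or $3$. Consider a reduced diagram on $\Sigma$ with $s$ singular vertices and $F$ faces, all of them $w$-faces. Let $D$ be the sum of the absolute values of their exponents. Then*
$$D\le2\bigl(F-\chi(\Sigma)\bigr)+\tfrac32\,s .$$

*Proof.* Use the schedule given by the random ranking of Corollary 10. By Lemma 4 and (3), every outcome satisfies
$$C\ge\chi(\Sigma)+D-F .$$

By Lemma 6, a regular vertex $v$ is a collision with probability at most $\frac12(\deg v-2)$. For a singular vertex, the probability is at most $1\le\frac12(\deg v-2)+\frac32$. By (1),
$$\mathbb E\,C\le F-\chi(\Sigma)+\tfrac32\,s .$$
Comparing the two bounds proves the theorem. ∎

On the sphere, this reads
$$D\le2F-4+\tfrac32\,s. \tag{8}$$

**Proof of Theorem 1(a).** Suppose that some nontrivial $a\in A\cup B$ is a product of $k$ conjugates of $w^{\pm m}$. Choose $a$ and $k$ with $k$ minimal; then $k\ge1$. Apply the construction of Section 2 to this relation, and take any component $P$.

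By (D2) and minimality, $\Delta(P)$ is reduced. At most one complementary region contains the hole for $a$. By (D1), the vertex of any other region is labelled by an element of $A\cup B$ that is a product of fewer than $k$ conjugates of $w^{\pm m}$. By minimality, this label is trivial. So $s\le1$. But $D=mF\ge2F$, contradicting (8). Hence $A$ and $B$ embed in $G$.

Next, suppose that nontrivial elements $a,a'\in A\cup B$ are conjugate in $G$. Take a relation consisting of $a$, $a'^{-1}$ and $k$ entries $w^{\pm m}$, with $k$ minimal. If $k>0$, any component gives a reduced diagram with $D\ge2F$. By (D1) and the embedding just proved, it has $s\le2$. This contradicts (8). So $k=0$, and $a$ and $a'$ are conjugate in $A*B$. ∎

**Proof of Theorem 1(b).** Suppose not. Then there is a relation with one entry $w^d$, where $m\nmid d$, and all other entries $w^{\pm m}$. Choose such a relation with as few entries as possible, and let $P$ be the component containing the hole for $w^d$.

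The diagram $\Delta(P)$ is reduced by (D2). It has $s=0$ by (D1) and part (a). Also $D\ge2F-1$. This contradicts (8). ∎

**Proof of Theorem 1(c) and Theorem 2.** Let $1\ne u\in\langle\langle w^m\rangle\rangle$ and put $k=\operatorname{Area}(u)$. By Theorem 1(a), $u$ is not conjugate into a factor. After conjugating, which does not increase its length, we may assume that its letters alternate cyclically between $A$ and $B$.

Take a relation consisting of $u$ and $k$ entries $w^{\pm m}$, and let $P$ be the component containing the hole for $u$. The diagram $\Delta(P)$ is reduced by (D2). All its vertices are regular, by (D1) and Theorem 1(a). Hence each complementary region of $P$ can be refilled by a disc without holes. By the minimality of $k$, every hole lies in $P$.

So $\Delta(P)$ has $k$ faces of exponent $\pm m$ and an exterior face with $|u|$ corners. Use the random schedule again. Lemma 4 and (3), with $d_\Phi\ge0$ for the exterior face, give
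$$C\ge1+(m-1)k .$$

At most $|u|$ vertices lie on the exterior face, and every vertex has degree at least $2$. By Lemma 6, Corollary 10 and (1),
$$\mathbb E\,C\le|u|+\theta\sum_v(\deg v-2)=|u|+2\theta(k-1).$$
Therefore
$$(m-1-2\theta)\operatorname{Area}(u)\le|u| .$$

Taking $\theta=1/2$ proves Theorem 1(c). For torsion-free factors we may take $\theta<1/2$, so the coefficient is positive for every $m\ge2$. This proves Theorem 2. ∎

**Proof of Corollary 3.** Put $A=H*\langle x\rangle$ and $B=\langle y\rangle$, with $x$ and $y$ of infinite order, and substitute $t=xy$. As a cyclic word, $v(xy)$ has $B$-letters $y^{\pm1}$. Its $A$-letter between $y^{\epsilon_{i-1}}$ and $y^{\epsilon_i}$ is
$$c_ix,\qquad x^{-1}c_i,\qquad c_i,\qquad x^{-1}c_ix$$
when $(\epsilon_{i-1},\epsilon_i)$ is $(+,+)$, $(-,-)$, $(+,-)$, $(-,+)$, respectively. All these letters have order greater than $3$. By Theorem 1(a), $H$ embeds in $(A*B)/\langle\langle v(xy)^m\rangle\rangle$, where $t=xy$ is a solution.

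If $H$ is torsion-free, every cyclically reduced $v$ involving $t$ satisfies the hypothesis. ∎

## 7. Sharpness

Take $w=ab$, $A=\langle a\rangle$ and $B=\langle b\rangle$, so that a face labelled $w^2$ is a square.

If $a$ and $b$ have order $4$, a square grid on the torus gives equality in Theorem 11. For $m=2$, the group $G$ is the Euclidean triangle group of type $(4,4,2)$. So Theorem 2 fails under the weaker hypothesis of Theorem 1.

If $a$ and $b$ have order $3$, the cube is a reduced diagram that violates Theorem 11. For $m=3$, the group $G$ is the Euclidean triangle group of type $(3,3,3)$, so Theorem 1(c) fails as well.

If $a$ and $b$ have order $2$, two squares of exponent $2$ glued along their boundaries violate Theorem 11. The remaining cases of Howie's conjecture therefore cannot follow from this inequality alone.
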